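# Isolation of the first q-eigenvalue and extinction profiles of fast diffusion on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Łojasiewicz–Simon inequality at every nonnegative solution of the subcritical Lane–Emden equation, with no assumption on the boundary. It follows that for $2<q<2^*$ the first $q$-eigenvalue of the Dirichlet Laplacian is isolated on every open set with compact Sobolev embedding. This answers a question of Brasco and Franzina. We then prove that nonnegative solutions of the fast diffusion equation, on any domain of finite measure, converge to a unique extinction profile uniformly in relative error. The global Harnack principle and the convergence rates known for smooth domains also hold. The proofs apply to Dirichlet forms, including fractional Laplacians and operators with measurable coefficients.

## 1. The problems and previous results

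Let $2<q<2^*=2N/(N-2)_+$ and $p=q-1$. We write $z^p$ for $|z|^{p-1}z$, and similarly $z^{1/p}$.

### The q-spectrum

An open set $\Omega\subset\mathbb R^N$ is *$q$-admissible* if $\mathcal D^{1,2}_0(\Omega)$ embeds compactly in $L^q(\Omega)$. Every open set of finite measure is $q$-admissible. A number $\lambda$ is a *$q$-eigenvalue* if
$$-\Delta u=\lambda\|u\|_q^{2-q}u^p$$
has a nonzero solution in $\mathcal D^{1,2}_0(\Omega)$. The least $q$-eigenvalue $\lambda_1$ is the sharp Poincaré–Sobolev constant.

For exponents $q<2$, the first eigenvalue can be an accumulation point of the spectrum. Brasco and Franzina [BF, §1.3] record the following problem:

> "For $2<q<2^*$, it is not known whether the first $q$-eigenvalue is isolated or not."

Isolation was known when $\lambda_1$ is simple, by an observation of Ercole. This covers balls and, by Lin's work, convex planar sets and exponents close to $2$. See Brasco, De Philippis and Franzina [BDF, §1.4], who list the question as open even for a spherical shell. For bounded $C^{1,1}$ domains, isolation can in fact be deduced from the gradient inequality in [FS, AS], by the short argument in Section 4. The difficulty is to prove such an inequality on general sets.

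### Extinction profiles

Solutions of $\partial_tu^p=\Delta u$ with zero boundary values vanish in finite time. The study of their profile at extinction began with Berryman and Holland [BH]. For nonnegative solutions on smooth bounded domains, the main results are these.

- DiBenedetto, Kwong and Vespri [DKV] proved the global Harnack principle.
- Feireisl and Simondon [FS] proved that each solution has a unique profile.
- Bonforte, Grillo and Vázquez [BGV] proved uniform convergence in relative error.
- Bonforte and Figalli [BoF] found the sharp rate for nondegenerate profiles.
- Choi, McCann and Seis [CMS] proved a dichotomy between this rate and algebraically slow convergence.

Rates in the energy norm, and their optimality, are studied in [A, AM, AIM]. The last of these contains a recent survey.

For the fractional Laplacian, Akagi and Salin [AS] proved uniqueness of the profile on $C^{1,1}$ domains. On smooth domains, König and Yu [KY] proved convergence in relative error. For nondegenerate profiles they obtained the sharp rate in the energy norm and a non-sharp rate in relative error.

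To our knowledge, uniqueness of a possibly degenerate profile and all the relative-error results have required at least a $C^{1,1}$ boundary. For the heat equation some restriction on the domain is necessary. The linear analogue of the global Harnack principle is intrinsic ultracontractivity, which fails on some bounded domains [DS]. We show that fast diffusion needs no such restriction.

### The idea

We start from the approach of Akagi and Salin [AS]. They work in the energy space and use a Łojasiewicz–Simon inequality of Feireisl–Simondon type [FS, ASS]. That inequality exploits the analyticity of $z^p$ for $z>0$, and boundary regularity is used to keep perturbations of a positive solution $\phi$ positive.

We measure perturbations against $\phi$ itself. In place of boundary regularity we prove that the Green operator $G$ satisfies
$$G(\phi^p\mathbf 1_{\{\phi\le\varepsilon\}})\le C\varepsilon^{\gamma}\phi$$
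for some $\gamma>0$. This holds on every admissible set because $p>1$. Superlinearity also yields an explicit parabolic barrier built from $\phi$ and the torsion function.

## 2. Setting and new results

Let $(\Omega,\mu)$ be a $\sigma$-finite measure space, and let $2<q<r<\infty$ and $p=q-1$. Let $H$ be a dense subspace of $L^2(\mu)$ which is a real Hilbert space with inner product $\mathcal E$ and norm $\|\cdot\|$. We assume throughout:

**(H1)** If $z\in H$ and $F:\mathbb R\to\mathbb R$ is 1-Lipschitz with $F(0)=0$, then $F(z)\in H$ and $\|F(z)\|\le\|z\|$.

**(H2)** $H$ embeds continuously in $L^r$ and compactly in $L^2$.

These hold for $\mathcal E(u,w)=\int\nabla u\cdot\nabla w$ on every $q$-admissible set, since admissibility is equivalent to compactness of the embedding in $L^2$ [BF, §2.2]. They remain true with symmetric, bounded, measurable, uniformly elliptic coefficients. They also hold for the restricted and spectral fractional Laplacians $(-\Delta)^\theta$ on any open set of finite measure, if $2<q<2N/(N-2\theta)_+$.

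Let $L:H\to H^*$ be the Riesz map, let $G=L^{-1}$, and let $\|\cdot\|_*$ be the dual norm. Put
$$J(w)=\tfrac12\|w\|^2-\tfrac1q\|w\|_q^q,\qquad \nabla J(w)=w-Gw^p,\qquad R(w)=\frac{\|w\|^2}{\|w\|_q^2}.$$
A *stationary state* is a solution $\phi\in H$ of $L\phi=\phi^p$. The $q$-eigenvalues are defined as above with $L$ in place of $-\Delta$, and $\lambda_1=\min R$.

**Theorem 1.** Let $\phi\ge0$ be a stationary state. There are $\sigma\in(0,\frac12]$ and $C,\delta>0$ such that
$$|J(w)-J(\phi)|^{1-\sigma}\le C\|\nabla J(w)\|\qquad\text{whenever } w\in H,\ \|w-\phi\|<\delta .$$

**Theorem 2.** Each bounded interval contains only finitely many $q$-eigenvalues that have a nonnegative eigenfunction. Only finitely many $q$-eigenvalues lie below
$$\Lambda:=2^{1-2/q}\lambda_1.$$
In particular, $\lambda_1$ is isolated on every $q$-admissible open set.

For the remaining results assume $\mu(\Omega)<\infty$. Consider the energy solution (see Section 5) of
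$$\partial_tu^p+Lu=0,\qquad u(0)=u_0\in H.\tag{1}$$
Put $\kappa=p/(p-1)$. For any $T>0$, the substitution
$$u(t)=\Big(\frac{T-t}{\kappa}\Big)^{1/(p-1)}v(s),\qquad s=\kappa\log\frac T{T-t}\tag{2}$$
turns (1) into the autonomous equation
$$\partial_sv^p+Lv=v^p.\tag{3}$$
By a solution of (3) we mean a function obtained in this way.

For a stationary state $\phi\geq0$, let $[h]$ be the least $M\ge0$ such that $|h|\le M\phi$ a.e., with $[h]=\infty$ if there is none. When $\phi>0$, the quantity $[v-\phi]=\|v/\phi-1\|_\infty$ is the relative error.

**Theorem 3.** Let $\phi\ge0$ be a stationary state. There are $\varepsilon_0,C>0$ such that every solution of (3), of any sign, satisfies
$$[v(s+1)-\phi]\le C\|v^p(s)-\phi^p\|_*\qquad\text{whenever } \|v^p(s)-\phi^p\|_*\le\varepsilon_0 .$$

For a nonzero stationary state $\phi$, let $\nu_j$ be the eigenvalues of the linearized problem
$$L\psi_j=(1+\nu_j)\,p|\phi|^{p-1}\psi_j.\tag{4}$$
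Call $\phi$ *nondegenerate* if no $\nu_j$ is zero. Let $\nu$ be the least positive $\nu_j$, or any positive number if there is none. This is the rate in [BoF, CMS, KY].

**Theorem 4.** Let $u_0\neq0$, and assume that $u_0\ge0$ or $R(u_0)<\Lambda$. Let $T$ be the extinction time and define $v$ by (2). After replacing $u$ by $-u$ if necessary, there is a nonzero stationary state $\phi\ge0$ with the following properties.

1. *Unique profile.* We have $v(s)\to\phi$ in $H$, and $[v(s)-\phi]\le Cs^{-\gamma}$ for some $\gamma>0$ and all large $s$. In particular, $u$ has one sign near extinction.
2. *Dichotomy.* Either $[v(s)-\phi]\le Ce^{-\nu s}$ for all large $s$, or $[v(s)-\phi]\ge c/s$ for all large $s$, with $c>0$. The second case can occur only if $\phi$ is degenerate.
3. *Global Harnack principle.* If $u_0\ge0$ and $\phi>0$ a.e., then for each $t_0\in(0,T)$ there is $C$ such that
$$C^{-1}(T-t)^{1/(p-1)}\phi\le u(t)\le C(T-t)^{1/(p-1)}\phi\qquad(t_0\le t<T).$$

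In the examples above, $\phi>0$ is automatic when $\Omega$ is connected. For the Laplacian on a smooth domain, $\phi$ is comparable to the distance to the boundary, and part 3 is the estimate of [DKV]. For fractional Laplacians, part 2 improves [KY] even on smooth domains.

Our last result gives the rate for sign-changing profiles. Akagi and Maekawa [AM] proved the energy estimate for the Laplacian, and the fractional case is listed as open in [KY, §1.2].

**Theorem 5.** Let $u_0\in H\setminus\{0\}$ be arbitrary, and define $v$ using the extinction time. Suppose $v(s_n)\to\phi$ in $H$ for some $s_n\to\infty$, where $\phi$ is a nondegenerate stationary state. Then, for large $s$,
$$\|v(s)-\phi\|+\|v(s)-\phi\|_\infty\le Ce^{-\nu s}.$$

We make no claim about discreteness of the whole $q$-spectrum, or about convergence to degenerate sign-changing profiles.

## 3. Green operator estimates

By interpolation, $H$ embeds compactly in $L^q$. By truncation, $H$ is dense in $L^q$. Hence $L^{q'}$ embeds compactly and injectively in $H^*$.

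If $F$ is nondecreasing and 1-Lipschitz with $F(0)=0$, then $\mathrm{id}-2F$ is 1-Lipschitz. Expanding $\|z-2F(z)\|^2\le\|z\|^2$ gives
$$\mathcal E(z,F(z))\ge\|F(z)\|^2.\tag{5}$$
Taking $F(z)=z_+$ shows that $G$ preserves order.

Put $\beta=1-2/r$. By (H1), $\mathcal E$ generates a symmetric Markov semigroup $P_t$. Varopoulos' theorem [D, Theorem 2.4.2] states that the embedding $H\subset L^r$ implies $\|P_t\|_{2\to\infty}\le Ct^{-1/(2\beta)}$. Also, $\|P_t\|_{2\to2}$ decays exponentially by (H2). Duality and interpolation give
$$\|P_t\|_{a\to b}\le Ce^{-c_at}\,t^{-(1/a-1/b)/\beta}\qquad(1<a<\infty,\ a\le b\le\infty)$$
with $c_a>0$. Since $G=\int_0^\infty P_t\,dt$, for these exponents we obtain
$$\|Gf\|_b\le C_{a,b}\|f\|_a\qquad\text{if }\ \tfrac1a-\tfrac1b<\beta.\tag{6}$$

Every stationary state is bounded. Indeed, suppose $\phi=G\phi^p$ lies in $L^b$ with $r\le b<\infty$. By (6), $\phi\in L^{\tilde b}$ whenever $b\le\tilde b\le\infty$ and $1/\tilde b>p/b-\beta$. Since $p/b-\beta\le 1/b-(r-q)/r$, finitely many steps reach $L^\infty$.

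For the rest of this section fix a stationary state $\phi\ge0$. Fix also a finite $a>\max\{2,1/\beta\}$ such that $\gamma_0:=p-1-2/a>0$.

**Lemma 6.** There is $C$ such that, for every $\varepsilon>0$:

(a) If $f\in L^2\cap L^a$ vanishes on $\{\phi\le\varepsilon\}$, then $|Gf|\le C\varepsilon^{-1}\|f\|_a\,\phi$.

(b) $G(\phi^p\mathbf 1_{\{\phi\le\varepsilon\}})\le C\varepsilon^{\gamma_0}\phi$.

*Proof.* (a) Let $M=\|Gf\|_\infty\le C\|f\|_a$ and $z=Gf-M\phi/\varepsilon$. Then $z_+=0$ on $\{\phi>\varepsilon\}$, so $fz_+=0$. By (5),
$$\|z_+\|^2\le\mathcal E(z,z_+)=\int fz_+-\frac M\varepsilon\int\phi^pz_+\le0 .$$
Thus $Gf\le M\phi/\varepsilon$. The same argument applies to $-f$.

(b) Put $\varepsilon_j=2^{-j}\varepsilon$ and $f_j=\phi^p\mathbf 1_{\{\varepsilon_{j+1}<\phi\le\varepsilon_j\}}$ for $j\geq0$. Then $\|f_j\|_a^a\le\varepsilon_j^{pa-2}\|\phi\|_2^2$, so (a) gives $Gf_j\le C\varepsilon_j^{\gamma_0}\phi$. The series $\sum f_j$ converges in $L^2$ to $\phi^p\mathbf 1_{\{\phi\le\varepsilon\}}$. Summing proves (b). ∎

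Part (a) is the classical domination principle. The decomposition into level sets in (b) is modelled on the lifetime estimate of Cranston and McConnell [CM].

Define the Banach space
$$Y=\{h\in H:[h]<\infty\},\qquad\|h\|_Y=\|h\|+[h],$$
and the operator $Ah=G(p\phi^{p-1}h)$. On $H$, this operator is compact, self-adjoint and nonnegative. It is bounded on $Y$, because $|Ah|\le p[h]\,G\phi^p=p[h]\phi$.

**Lemma 7.** If $h\in H$ and $h-Ah\in Y$, then $h\in Y$.

*Proof.* Let $f=h-Ah$. Since $f\in L^2\cap L^\infty$ and $\phi$ is bounded, finitely many applications of (6) to $h=f+Ah$ give $h\in L^a$.

Split $A=A_1+A_2$, where
$$A_1k=G(p\phi^{p-1}\mathbf 1_{\{\phi\le\varepsilon\}}k).$$
By Lemma 6(a), $A_2h\in Y$. We have $\|A_1k\|\le C\varepsilon^{p-1}\|k\|$ for $k\in H$. By Lemma 6(b), $[A_1k]\le C\varepsilon^{\gamma_0}[k]$ for $k\in Y$.

For small $\varepsilon$, the operator $I-A_1$ is therefore invertible on both $H$ and $Y$. Since $(I-A_1)h=f+A_2h\in Y$, we conclude that $h\in Y$. ∎

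## 4. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** We carry out Simon's finite-dimensional reduction [S] in the two spaces $H$ and $Y$, in the manner of Chill [C].

Since $q>2$, the functional $J$ is $C^2$ on $H$. Thus $\mathcal F(h):=\nabla J(\phi+h)$ is $C^1$ from $H$ to $H$, with $\mathcal F(0)=0$ and $\mathcal F'(0)=I-A$.

Set $h/\phi=0$ where $\phi=0$. For $\|h\|_Y<1$, the binomial series gives
$$\mathcal F(h)=h-\sum_{n\ge1}\binom pn G\big(\phi^p(h/\phi)^n\big),\qquad
\|\phi+h\|_q^q=\sum_{n\ge0}\binom qn\int\phi^q(h/\phi)^n .$$
The $n$-linear map $(h_1,\dots,h_n)\mapsto G(\phi^p\prod_i(h_i/\phi))$ from $Y^n$ to $Y$ has norm at most $1+C\|\phi^p\|_{q'}$, independently of $n$. The $n$-linear forms in the second series have norm at most $\|\phi\|_q^q$. Hence $\mathcal F$, with values in $Y$, and $J(\phi+\cdot)$ are real analytic near $0\in Y$.

The kernel $\mathcal N=\ker(I-A)\subset H$ is finite dimensional, and $\mathcal N\subset Y$ by Lemma 7. Let $P$ be the orthogonal projection of $H$ onto $\mathcal N$. By the Fredholm alternative, $I-A+P$ is an isomorphism of $H$. By Lemma 7 it is also a bounded bijection of $Y$, and hence an isomorphism of $Y$.

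By the inverse function theorem, $\mathcal F+P$ has a $C^1$ Lipschitz inverse $\Psi$ near $0\in H$. By the analytic inverse function theorem, it has an analytic inverse near $0\in Y$. Local uniqueness in $H$ shows that the two inverses agree near $0\in Y$. Therefore
$$\Gamma(\xi)=J(\phi+\Psi(\xi)),\qquad\xi\in\mathcal N,$$
is analytic near $0$. Łojasiewicz's gradient inequality for analytic functions of finitely many variables gives $\sigma\in(0,\frac12]$ such that, for small $\xi$,
$$|\Gamma(\xi)-J(\phi)|^{1-\sigma}\le C|\nabla\Gamma(\xi)|\le C\|\mathcal F(\Psi(\xi))\|.\tag{7}$$
If $\mathcal N=\{0\}$, this is trivial.

Now let $h\in H$ be small, and put $\xi=Ph$. Since $h=\Psi(\xi+\mathcal F(h))$, we have $\|h-\Psi(\xi)\|\le C\|\mathcal F(h)\|$. It follows that $\|\mathcal F\|\le C\|\mathcal F(h)\|$ on the segment from $h$ to $\Psi(\xi)$. Hence
$$\|\mathcal F(\Psi(\xi))\|\le C\|\mathcal F(h)\|,\qquad |J(\phi+h)-\Gamma(\xi)|\le C\|\mathcal F(h)\|^2 .$$
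Together with (7) and $2(1-\sigma)\ge1$, this proves the theorem. ∎

**Proof of Theorem 2.** By scaling, the $q$-eigenvalues are the numbers $\lambda=\|\phi\|_q^{q-2}$, where $\phi$ is a nonzero stationary state. For such $\phi$,
$$\|\phi\|^2=\|\phi\|_q^q=\lambda^{q/(q-2)},\qquad J(\phi)=\big(\tfrac12-\tfrac1q\big)\lambda^{q/(q-2)}.$$

Suppose that stationary states $\phi_n\ge0$ have distinct, bounded eigenvalues. Since $\phi_n=G\phi_n^p$ and $G:L^{q'}\to H$ is compact, a subsequence converges in $H$ to a stationary state $\phi\ge0$. Theorem 1 gives $J(\phi_n)=J(\phi)$ for all large $n$ in this subsequence. This contradiction proves the first assertion.

If a stationary state $\phi$ changes sign, then (5) gives
$$\lambda_1\|\phi_\pm\|_q^2\le\|\phi_\pm\|^2\le\|\phi_\pm\|_q^q.$$
Hence $\|\phi\|_q^q\ge2\lambda_1^{q/(q-2)}$, that is, $\lambda\ge\Lambda$. So all eigenfunctions with eigenvalue below $\Lambda$ have one sign, and the first assertion applies to them. ∎

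## 5. Basic properties of the flow

From now on $\mu(\Omega)<\infty$. For Laplacians and fractional Laplacians, the facts in this section are essentially known [AS, BII]. We prove them under (H1) and (H2).

### Existence and time regularity

Consider the functional $\rho\mapsto\frac1{q'}\|\rho\|_{q'}^{q'}$ on the Hilbert space $H^*$, with value $+\infty$ outside $L^{q'}$. It is convex and lower semicontinuous. Its subdifferential is $u^p\mapsto Lu$, with domain $\{u^p:u\in H\}$.

By [Br, Theorem 3.1], for each $u_0\in H$ there is a unique solution of (1) such that $u^p:[0,\infty)\to H^*$ is Lipschitz. Moreover, for every $t\ge0$ we have $u(t)\in H$ and $\|u(t)\|\le\|u_0\|$, and the right derivative of $u^p$ at $t$ is $-Lu(t)$.

Put $U(t)=\int_t^{t+\tau}u$. Then $u^p(t+\tau)-u^p(t)=-LU(t)$ and $u(t+\tau)-u(t)=U'(t)$. Hölder's inequality and the bound
$$|z_1^p-z_2^p|^2\le p(|z_1|+|z_2|)^{p-1}(z_1^p-z_2^p)(z_1-z_2)$$
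give
$$\int_0^{t_1}\|u^p(t+\tau)-u^p(t)\|_{q'}^2\,dt\le -C\int_0^{t_1}\mathcal E(U,U')\,dt\le C\|U(0)\|^2\le C\tau^2 .$$
Since $L^{q'}$ is reflexive,
$$u^p\in W^{1,2}_{\rm loc}([0,\infty);L^{q'}).\tag{8}$$
The same holds for solutions of (3). This justifies the chain rules used below.

### Comparison

**Lemma 8.** Let $\iota\in\{0,1\}$, and let $v$ solve $\partial_sv^p+Lv=\iota v^p$ on an interval $[s_0,s_1]$. Let $W=\widetilde W+\delta(s)$, where $\delta(s)\geq0$ is constant in space, $\widetilde W(s)\in H$, and $L\widetilde W(s)\in L^{q'}$ for a.e. $s$. Assume that $W^p\in W^{1,1}(s_0,s_1;L^1)$ and
$$\partial_sW^p+L\widetilde W\ge\iota W^p .$$
If $v(s_0)\le W(s_0)$, then $v\le W$ on $[s_0,s_1]$.

*Proof.* Fix $s$ and put $z=v-\widetilde W$, so that $\{v>W\}=\{z>\delta\}$. Apply (5) with $F(z)=\min\{(z-\delta)_+,\varepsilon\}$, divide by $\varepsilon$, and let $\varepsilon\to0$. This gives $\int_{\{v>W\}}Lz\ge0$ for a.e. $s$. Hence
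$$\frac d{ds}\int(v^p-W^p)_+\le\iota\int(v^p-W^p)_+ ,$$
and Gronwall's lemma applies. ∎

In particular, $u_0\ge0$ implies $u\ge0$. In that case, compare $u$ with the solutions $\ell^{-1/(p-1)}u(\ell t)$, $\ell\ge1$. This gives the Bénilan–Crandall monotonicity:
$$t\mapsto t^{-1/(p-1)}u(t)\ \text{ is nonincreasing.}\tag{9}$$

### Extinction and limit points

Let $u_0\ne0$. Put $\mathsf a=\|u^p\|_*^2$ and $\mathsf b=\|u\|_q^q$. Then
$$\mathsf a'=-2\mathsf b,\qquad \mathsf b'=-q'\|u\|^2,\qquad \mathsf b^2\le\mathsf a\|u\|^2.$$
While $u\neq0$, the dual Rayleigh quotient $Q=\mathsf b^{2/q'}/\mathsf a$ therefore satisfies
$$(\log Q)'=-2\|u\|^2/\mathsf b+2\mathsf b/\mathsf a\le0,\qquad Q(0)\le R(u_0).$$
By duality, $Q\ge\lambda_1$. Since $(\mathsf a^{1-q'/2})'=-(2-q')Q^{q'/2}$, the solution vanishes at a finite time $T$, and $\mathsf a\asymp(T-t)^{2\kappa}$. With this $T$ in (2),
$$\|v^p(s)\|_*\asymp1,\qquad\|v(s)\|_q\asymp1.\tag{10}$$

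For any two solutions $v_1,v_2$ of (3), the difference $y=v_1^p-v_2^p$ satisfies
$$\frac12\frac d{ds}\|y\|_*^2+\int y\,(v_1-v_2)=\|y\|_*^2,\tag{11}$$
and the integral is nonnegative.

Put $g(s)=\|\nabla J(v(s))\|=\|\partial_s^+v^p\|_*$. Apply (11) to $v$ and $v(\cdot+\tau)$, and let $\tau\downarrow0$. This shows that $e^{-s}g(s)$ is nonincreasing.

As in [AS], we use the Lyapunov functional
$$K(w)=\tfrac1{q'}\|w\|_q^q-\tfrac12\|w^p\|_*^2.$$
Direct computation gives
$$K=J-\tfrac12\|\nabla J\|^2,\qquad \frac d{ds}K(v(s))=-g(s)^2.\tag{12}$$
By (10), $K(v(s))$ is bounded, so $g\in L^2(0,\infty)$. Consequently
$$g(s)^2\le e^2\int_{s-1}^sg^2\longrightarrow0.\tag{13}$$

Now $v=Gv^p+\nabla J(v)$, and $G:L^{q'}\to H$ is compact. Hence there are $s_n\to\infty$ and a nonzero stationary state $\phi$ such that $v(s_n)\to\phi$ in $H$. The quotient $Q$ is invariant under scalar multiplication, and its value at $\phi$ is $\|\phi\|_q^{q-2}$. Therefore
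$$\|\phi\|_q^{q-2}\le R(u_0).\tag{14}$$

## 6. Proof of Theorem 3

We first pass from $H^*$ to $L^\infty$ by De Giorgi's method. A barrier then takes us from $L^\infty$ to relative error. Both steps are linear in the size of the perturbation.

**Lemma 9.** Let $\phi$ be any stationary state, let $v$ solve (3), and let $0<\tau\le1$. Then $v(\tau)\in L^\infty$. Moreover, there are $c,C>0$, independent of $v$, such that
$$\|v(\tau)-\phi\|_\infty\le C\|v^p(0)-\phi^p\|_*\qquad\text{if }\ \|v^p(0)-\phi^p\|_*\le c.$$

*Proof.* Put
$$h=v-\phi,\qquad y=v^p-\phi^p,\qquad D=(|\phi|+|h|)^{p-1}h^2.$$
We use the elementary estimate
$$|(z+\xi)^p-z^p|\asymp(|z|+|\xi|)^{p-1}|\xi|\qquad(z,\xi\in\mathbb R).\tag{15}$$
It gives $yh\asymp D$. So (11) yields $\int_0^\tau\!\int D\le C\|y(0)\|_*^2$.

Let $k>0$. For $j\ge1$ set
$$k_j=k(1-2^{-j}),\qquad \tau_j=\tau(\tfrac12-2^{-j}),\qquad F_j(\xi)=\operatorname{sgn}(\xi)(|\xi|-k_j)_+,$$
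$$B_j=p\int_0^h|\phi+\xi|^{p-1}F_j(\xi)\,d\xi,\qquad I_j=\int_{\tau_j}^\tau\int_{\{|h|>k_j\}}D .$$

*Bounds for $B_j$.* We have $0\le B_j\le yh\,\mathbf 1_{\{|h|>k_j\}}\le CD\,\mathbf 1_{\{|h|>k_j\}}$.

On the set $O_j=\{|h|>k_{j+1}\}$ we have $|F_j(h)|\ge2^{-j-1}|h|$. At a point of $O_j$ with $h>0$, put $\ell=2^{-j-2}h$. Then $F_j\ge\ell$ on $[h-\ell,h]$. Using (15) and $|v|+|h|\ge\frac12(|\phi|+|h|)$, we obtain
$$B_j\ge\ell\big(v^p-(v-\ell)^p\big)\ge c(|v|+\ell)^{p-1}\ell^2\ge c\,2^{-jq}D.$$
The case $h<0$ is symmetric.

*Energy estimate.* Test $\partial_sy+Lh=y$ with $F_j(h)$. As a function of $v^p$, the quantity $B_j$ is $C^1$ with derivative $F_j(h)$. So (5) and (8) give
$$\frac d{ds}\int B_j+\|F_j(h)\|^2\le C\int_{\{|h|>k_j\}}D .$$
Multiply by a time cutoff rising linearly from $0$ at $\tau_j$ to $1$ at $\tau_{j+1}$, and integrate:
$$\sup_{[\tau_{j+1},\tau]}\int B_j+\int_{\tau_{j+1}}^\tau\|F_j(h)\|^2\,ds\le C2^jI_j.\tag{16}$$

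*Iteration.* Put $M_k=k^{2-r}+k^{q-r}$. On $O_j$,
$$D\le C(h^2+|h|^q)\le CM_k|h|^r\le C2^{jr}M_k|F_j(h)|^r.$$
Since $\beta+2/r=1$, the embedding $H\subset L^r$ gives
$$\int_{O_j}D=\Big(\int_{O_j}D\Big)^\beta\Big(\int_{O_j}D\Big)^{2/r}\le C^jM_k^{2/r}\Big(\int B_j\Big)^\beta\|F_j(h)\|^2 .$$
Integrating in time and using (16), we find
$$I_{j+1}\le C^jM_k^{2/r}I_j^{1+\beta}.$$
This recursion implies $I_j\to0$ provided $I_1\le cM_k^{-2/(r-2)}$. In that case $|h|\le k$ a.e. in $\Omega\times(\tau/2,\tau)$, and also at time $\tau$ by continuity in $L^q$.

Recall that $I_1\le C\|y(0)\|_*^2$. Since $M_k\to0$ as $k\to\infty$, the condition on $I_1$ holds for large $k$. This proves boundedness. For $k\le1$ we have $M_k^{-2/(r-2)}\ge ck^2$. So when $\|y(0)\|_*$ is small, the condition holds for every $k\in(C\|y(0)\|_*,1]$. ∎

**Lemma 10.** There is $c_0>0$ with the following property. Let $\phi\ge0$ be a stationary state, let $v$ solve (3), and let
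$$0<\tau\le3^{-p},\qquad0<\eta\le\tfrac13,\qquad\delta_0=c_0\eta\tau^{1/(p-1)}.$$
If $v(0)\le\phi+\delta_0$, then $v(\tau)\le(1+\eta)\phi$. If $v(0)\ge\phi-\delta_0$, then $v(\tau)\ge(1-\eta)\phi$.

*Proof.* Let $\omega=1+G1$. By (6), $1\le\omega\le\bar\omega$ for a constant $\bar\omega$. For $0\le s\le\tau$ define
$$\delta(s)=\delta_0(1-s/\tau)^\kappa,\qquad z=\eta\,\frac s\tau\,\phi+\delta(s)\,\omega,\qquad W=\phi\pm z .$$
Then $z(0)\ge\delta_0$ and $z(\tau)=\eta\phi$. Also $z-\delta\in H$, and
$$L(z-\delta)=\eta(s/\tau)\phi^p+\delta\ge\delta.$$
We apply Lemma 8 to $v$ and $\phi+z$ for the upper bound, and to $-v$ and $-\phi+z$ for the lower bound. In both cases it suffices to check that
$$p|W|^{p-1}\partial_sz+\delta\ge|W^p-\phi^p|.\tag{17}$$

Put $d=-\tau\delta'=\kappa\delta_0(1-s/\tau)^{\kappa-1}$. Then $d\ge\delta$. Since $(\kappa-1)p=\kappa$, we have
$$d^p=\kappa^p\delta_0^{p-1}\delta,\qquad \tau\,\partial_sz=\eta\phi-d\omega,\qquad0\le z\le\eta\phi+d\omega .$$

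*Where $\eta\phi\ge2d\omega$.* Here $z\le\frac32\eta\phi\le\frac12\phi$ and $\partial_sz\ge\eta\phi/(2\tau)$. Therefore
$$p|W|^{p-1}\partial_sz\ge\frac{p\eta}\tau\Big(\frac\phi2\Big)^p\ge p\eta\Big(\frac{3\phi}2\Big)^p\ge|W^p-\phi^p| .$$

*Where $\eta\phi<2d\omega$.* Here $z\le3d\bar\omega\le d\bar\omega/\tau$, and $\phi+z\le3d\bar\omega/\eta$, and $\partial_sz\ge-d\bar\omega/\tau$. Therefore
$$|W^p-\phi^p|-p|W|^{p-1}\partial_sz\le2p\Big(\frac{3d\bar\omega}\eta\Big)^{p-1}\frac{d\bar\omega}\tau=2p\,3^{p-1}(\kappa\bar\omega)^pc_0^{p-1}\,\delta .$$
Choose $c_0$ so that the coefficient of $\delta$ equals $1$. Then (17) holds in both regions. ∎

**Proof of Theorem 3.** Apply Lemma 9 on the first part of $[s,s+1]$, of length $1-3^{-p}$. Then apply Lemma 10 on the remaining part, with $\tau=3^{-p}$ and $\eta=C\|v^p(s)-\phi^p\|_*$. ∎

## 7. Proofs of Theorems 4 and 5

Let $\phi=\lim v(s_n)$ be the stationary state found in Section 5. Write $h=v-\phi$ and $y=v^p-\phi^p$.

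### Theorem 4, part 1

If $u_0\ge0$, then $\phi\ge0$. If $R(u_0)<\Lambda$, then $\phi$ has one sign, by (14) and the proof of Theorem 2. So we may assume $\phi\ge0$.

By (12), the function $E(s)=K(v(s))-J(\phi)$ is nonincreasing, tends to $0$, and satisfies $E\le J(v)-J(\phi)$. If $E$ vanishes at some time, then $v=\phi$ from that time on. Assume therefore that $E>0$.

Let $\sigma,\delta$ be as in Theorem 1. Since $h=\nabla J(v)+Gy$, we have $\|h\|\le g+\|y\|_*$. By (13), whenever $s$ is large and $\|y(s)\|_*<\delta/2$, Theorem 1 gives
$$E^{1-\sigma}\le Cg.\tag{18}$$
Since $E'=-g^2$, at almost every such time
$$\|\partial_sy\|_*=g\le-C(E^\sigma)'.\tag{19}$$

Starting from $s_n$, we get
$$\|y(s)\|_*\le\|y(s_n)\|_*+CE(s_n)^\sigma$$
for as long as $\|y\|_*<\delta/2$. The right side tends to $0$ as $n\to\infty$. By continuity, for large $n$ this bound holds for all $s\ge s_n$. Hence $y\to0$ in $H^*$ and $h\to0$ in $H$.

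Integrating (19) from $s$ to $\infty$ gives
$$\|y(s)\|_*\le CE(s)^\sigma.\tag{20}$$
We may decrease $\sigma$ so that $\sigma<\frac12$. Then $E'\le-cE^{2-2\sigma}$ gives $E\le Cs^{-1/(1-2\sigma)}$. Part 1 now follows from (20) and Theorem 3.

### Theorem 4, part 2

As in [CMS], we use a spectral splitting of Merle–Zaag type [MZ], here in $H^*$.

Put $m=p\phi^{p-1}$ and $\mathcal H=L^2(m\,d\mu)$. The restrictions of functions in $H$ are dense in $\mathcal H$. So the spectral theorem for $A$ gives an orthonormal basis $(\psi_j)$ of $\mathcal H$ consisting of solutions of (4). Each $\nu_j$ exceeds $-1$, and only finitely many lie below any given number.

Set $\varepsilon(s)=C\|y(s-1)\|_*$, with $C$ from Theorem 3. Then $\varepsilon(s)\to0$, and $|h|\le\varepsilon\phi$ for large $s$. Write $y=mw$, with $w=0$ where $\phi=0$. By Taylor's formula, $f:=h-w$ satisfies $|f|\le C\varepsilon|w|$.

Let $w_j,f_j$ be the coefficients of $w,f$ in the basis $(\psi_j)$. Testing $\partial_sy=y-Lh$ with $\psi_j$ gives
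$$w_j'=-\nu_jw_j-(1+\nu_j)f_j .\tag{21}$$
The functions $m\psi_j$ are orthogonal in $H^*$, with squared norms $1/(1+\nu_j)$. Define
$$Z=\sum_{\nu_j\le0}\frac{w_j^2}{1+\nu_j},\qquad S=\sum_{\nu_j>0}\frac{w_j^2}{1+\nu_j},\qquad\mathcal D=\sum_{\nu_j>0}\frac{\nu_jw_j^2}{1+\nu_j}.$$
Then
$$\|y\|_*^2=Z+S,\qquad\mathcal D\ge\nu S,\qquad\sum_j|f_jw_j|\le C\varepsilon\|w\|_{\mathcal H}^2\le C\varepsilon(Z+\mathcal D).$$
In these coordinates, (11) reads
$$\tfrac12(Z+S)'=-\sum_j\frac{\nu_jw_j^2}{1+\nu_j}-\sum_jf_jw_j .$$

Let $\nu_-=\min\{|\nu_j|:\nu_j\le0\}$. This set is nonempty because $\phi$ itself solves (4), and $\nu_->0$ exactly when $\phi$ is nondegenerate. Differentiating the finite sum $Z$ by (21) and subtracting, we obtain
$$Z'\ge2\nu_-Z-C_1\varepsilon(Z+\mathcal D),\qquad S'\le-2\mathcal D+C_1\varepsilon(Z+\mathcal D).\tag{22}$$

Choose $s_0$ so that (22) holds and $3C_1\varepsilon\le\min\{1,\nu\}$ for $s\ge s_0$. For $i=1,2$, the function $V_i=iZ-S$ then satisfies
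$$V_i'\ge2\nu_-Z+\nu S-3C_1\varepsilon Z\ge2\nu_-Z-3C_1\varepsilon V_i.\tag{23}$$

*Case 1: $Z\le S$ for all $s\ge s_0$.* By (22), $S'\le(-2\nu+C\varepsilon)S$. So $S$ decays exponentially, and hence $\varepsilon$ is integrable. The same inequality now gives $\|y\|_*^2\le2S\le Ce^{-2\nu s}$. By Theorem 3, $[h]\le Ce^{-\nu s}$.

*Case 2: $V_1>0$ at some time $s\ge s_0$.* By (23), $V_1$ remains positive. If $\nu_->0$, then (23) and $Z\ge V_1$ show that $V_1$ is eventually increasing. This contradicts $V_1\to0$, so $\phi$ is degenerate.

Since $S<Z$, we have $V_2\asymp\|y\|_*^2$. By (23), $V_2(s-1)\le CV_2(s)$ for large $s$, and so $\varepsilon(s)\le CV_2(s)^{1/2}$. Inserting this in (23) gives $V_2'\ge-CV_2^{3/2}$, whence $V_2\ge cs^{-2}$. Finally, $|y|\le C[h]\phi^p$ implies $[h]\ge c\|y\|_*\ge c/s$.

### Theorem 4, part 3

By part 1, both bounds hold on some interval $[t_*,T)$. By (9), the lower bound extends to $[t_0,T)$. It remains to prove that $u(t)\le C\phi$ for $t\ge t_0$.

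Put $t_1=t_0/2$. By Lemma 9, $u(t_1/2)$ is bounded. By (9) and equation (1),
$$u(t_1)\le C\int_{t_1/2}^{t_1}u\,dt=C\,G\big(u^p(t_1/2)-u^p(t_1)\big)\le C\,G1 .$$
Lemma 6(a) and (6) give, for every $\varepsilon>0$,
$$G1\le C\varepsilon^{-1}\phi+C\mu(\{\phi\le\varepsilon\})^{1/a}.$$
The last term tends to $0$ with $\varepsilon$, since $\phi>0$ a.e. So for all sufficiently large $M$,
$$u(t_1)\le M\phi+\tfrac13c_0t_1^{1/(p-1)}.$$
Choose such an $M$ with $\tau:=t_1M^{1-p}\le3^{-p}$.

Apply the substitution (2) to $u(t_1+\cdot)$, with $\kappa M^{p-1}$ in place of $T$. The resulting solution $\hat v$ of (3) satisfies
$$\hat v(0)=u(t_1)/M\le\phi+\tfrac13c_0\tau^{1/(p-1)}.$$
Lemma 10 with $\eta=\frac13$ gives $\hat v(\tau)\le2\phi$. The rescaled time $\tau$ corresponds to
$$t_2=t_1+\kappa M^{p-1}(1-e^{-\tau/\kappa})\le2t_1=t_0 .$$
Thus $u(t_2)\le2M\phi$. The function $2M\phi$ is a time-independent supersolution of (1). By Lemma 8, $u(t)\le2M\phi$ for all $t\ge t_2$. This completes the proof of Theorem 4. ∎

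### Proof of Theorem 5

Let $Ah=G(p|\phi|^{p-1}h)$. By nondegeneracy, $I-A$ is invertible on $H$. The second derivative of $J$ is locally Hölder continuous with exponent $\alpha=\min\{1,p-1\}$. By (12), for small $h\in H$,
$$\nabla J(\phi+h)=(I-A)h+O(\|h\|^{1+\alpha}),$$
$$K(\phi+h)-J(\phi)=\tfrac12\mathcal E\big(A(I-A)h,h\big)+O(\|h\|^{2+\alpha}).$$
The nonzero eigenvalues of $A$ are $1/(1+\nu_j)$, so $A(I-A)\le\nu^{-1}(I-A)^2$. Hence, whenever $v(s)$ is close to $\phi$,
$$\|h\|\asymp g,\qquad E\le\Big(\frac1{2\nu}+Cg^\alpha\Big)g^2 .$$

This gives (18) with $\sigma=\frac12$. The argument leading to (20) then shows that $v\to\phi$ in $H$ and $\|y\|_*\le CE^{1/2}$. For large $s$ we obtain
$$E'=-g^2\le-(2\nu-Cg^\alpha)E .$$
So $E$ decays exponentially. By (13), $g(s)^2\le e^2E(s-1)$, and hence $g^\alpha$ is integrable. The differential inequality now gives $E\le Ce^{-2\nu s}$. Therefore $\|h\|+\|y\|_*\le Ce^{-\nu s}$, and Lemma 9 gives the same bound for $\|h\|_\infty$. ∎
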